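\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sav}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Anisotropic curvature flow past singularities]{Anisotropic curvature flow of surfaces is smooth at almost every time}
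\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{anisotropy, anisotropic curvature flow, partial regularity, level set flow, minimizing movements}
\subjclass[2020]{53E10, 49Q20, 35B65, 35D40}

\begin{abstract}
We study anisotropic mean curvature flow in $\R^3$ past its singularities. For every smooth even elliptic anisotropy, every smooth even mobility and every bounded initial set of class $C^2,$ we prove that the innermost and the outermost flows are smooth embedded classical flows outside a closed set of times of measure zero. Their genus does not increase, and they satisfy the energy identity across all singular times. If there is no fattening, the same holds for every generalized minimizing movement. The proof uses no monotonicity formula. It rests on an integral estimate for the logarithm of the curvature of inscribed Wulff shapes.
\end{abstract}

\maketitle

\section{Introduction}

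This paper concerns the regularity of bounded sets $E(t)\subset\R^3$ moving by the law
\begin{equation}\label{flow}
\begin{cases}
v_{E(t)}=-\psi(\nu_{E(t)})\,\kappa_{E(t)} & \text{on $\p E(t),$ $t>0,$}\\
E(0)=E_0.
\end{cases}
\end{equation}
Here $v_E$ is the normal velocity, $\nu_E$ is the outer unit normal, and $\kappa_E=\dv_{\p E}D\Phi(\nu_E)$ is the first variation of the perimeter $P_\Phi(E):=\int_{\p^*E}\Phi(\nu_E)\,d\cH^2.$ The \emph{anisotropy} $\Phi$ and the \emph{mobility} $\psi$ are always even, positively one-homogeneous, and positive and $C^\infty$ away from the origin. Moreover $\Phi$ is \emph{elliptic}, i.e., $\Phi-\lambda|\cdot|$ is a norm for some $\lambda>0.$

A classical solution of \eqref{flow} exists up to a maximal time $T^\dag.$ The generalized minimizing movements (GMM) of \cite{ATW,LS} exist for all times, and they agree with the classical solution before $T^\dag$ \cite{ATW}. Kholmatov \cite{Kh} developed this theory for forced anisotropic flows of droplets, and proved the consistency in dimension at most three. Such results leave open whether a weak solution is ever classical again after $T^\dag.$ We show that the two extremal weak solutions are classical at almost every time.

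\begin{definition}[\textbf{Innermost and outermost flows \cite{CGG,ES1,Giga}}]
Let $\sd_{E_0}$ be the signed distance from $\p E_0,$ negative in $E_0,$ and let $u$ be the viscosity solution of
\begin{equation}\label{levelset}
u_t=\psi(Du)\dv D\Phi(Du),\qquad u(\cdot,0)=-\sd_{E_0}.
\end{equation}
The families $E^-(t):=\{u(\cdot,t)>0\}$ and $E^+(t):=\{u(\cdot,t)\ge0\}$ are the \emph{innermost} and the \emph{outermost} flow starting from $E_0.$
\end{definition}

By the genus of a closed surface we mean the sum of the genera of its components. Our main result reads as follows.

\begin{theorem}[\textbf{Smoothness at almost every time}]\label{teo:main}
Let $E_0\subset\R^3$ be a bounded open set of class $C^2,$ and let $E(\cdot)$ be either $E^-(\cdot)$ or $E^+(\cdot).$ There is an open set $J\subset(0,+\infty),$ whose complement in $(0,+\infty)$ has measure zero, such that:
\begin{itemize}
\item[\rm(a)] on each component of $J$ the sets $E(t)$ have smooth embedded (possibly empty) boundaries, which solve \eqref{flow} classically;

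\item[\rm(b)] if $\rho(t)$ is the largest radius for which $E(t)$ satisfies the interior and exterior ball conditions, then
$$
\int_J\log^+\frac1{\rho(t)}\,dt<+\infty;
$$

\item[\rm(c)] the genus of $\p E(t)$ is nonincreasing on $J;$

\item[\rm(d)] $E(t)$ has finite perimeter for every $t\ge0,$ and for every $\zeta\in C^1(\R^3)$ the functions $t\mapsto\int_{E(t)}\zeta\,dx$ and $t\mapsto\int_{\p^*E(t)}\zeta\,\Phi(\nu)\,d\cH^2$ are absolutely continuous. In particular,
\begin{equation}\label{energy_identity}
P_\Phi(E(t))+\int_0^t\!\!\int_{\p E(s)}\psi(\nu)\,\kappa^2\,d\cH^2ds=P_\Phi(E_0)\qquad\text{for all $t\ge0.$}
\end{equation}
\end{itemize}
\end{theorem}

The set $E_0$ is not assumed to be generic, mean convex or nonfattening, and $\Phi$ may be far from the Euclidean norm. Let us compare the theorem with earlier work.

\begin{itemize}
\item For $\Phi=\psi=|\cdot|,$ smoothness at almost every time is due to Bamler and Kleiner \cite{BK}. It is a consequence of their proof of Ilmanen's multiplicity one conjecture \cite{Ilmanen}; see also \cite{First} for the first singular time. Their argument uses Huisken's monotonicity formula, which has no known anisotropic counterpart. Already for stationary surfaces, monotonicity formulas of the usual kind single out the area \cite{Allard}.

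\item For general $\Phi,$ Tonegawa \cite{Tonegawa}, extending \cite{ES4}, proved that almost every level set of $u$ is a unit density Brakke flow. Recently Antonini, De Rosa, Morini and Stuvard \cite{ADMS} proved in every dimension that the GMM starting from a nonfattening set is a unit density Brakke flow and a distributional solution. This gives the inequality $\le$ in \eqref{energy_identity}. These results do not give smooth time slices, and we know of no earlier result that does so for general data after $T^\dag.$

\item In the Euclidean case \cite{BK} contains more: all blow-ups have multiplicity one, and the singular set has parabolic dimension at most one. We do not prove the anisotropic versions of these two statements.
\end{itemize}

For minimizing movements and for droplets we obtain the following.

\begin{corollary}\label{cor:gmm}
\begin{itemize}
\item[\rm(a)] Let $E_0$ be as in Theorem \ref{teo:main}, let $\psi$ be a norm, and assume that $|\{u(\cdot,t)=0\}|=0$ for a.e.\ $t.$ Then every GMM starting from $E_0$ has a representative satisfying {\rm(a)--(d)} of Theorem \ref{teo:main}.

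\item[\rm(b)] Let $\Omega:=\R^2\times(0,+\infty),$ and let $\Phi$ and $\psi$ be even in the third variable. Let $E_0\subset\Omega$ be a bounded droplet whose free boundary is $C^2$ up to $\p\Omega$ and satisfies Young's law $D\Phi(\nu)\cdot\mathbf e_3=0$ there. Then there is an $L^1$-continuous evolution of droplets starting from $E_0$ which solves \eqref{flow} in $\Omega,$ with Young's law, classically on an open set of times of full measure. It satisfies \eqref{energy_identity} relative to $\Omega.$
\end{itemize}
\end{corollary}

We do not treat the forcing terms and general adhesion coefficients of \cite{Kh}. They can drive distinct parts of the surface into each other and create handles, which our proof has to exclude.

The main tool is an a priori estimate for smooth flows. For $x\in\p E$ let $1/\mu_+(x)$ and $1/\mu_-(x)$ be the radii, truncated at $1,$ of the largest Wulff shapes touching $\p E$ at $x$ from inside and from outside. Set $m:=\mu_++\mu_-.$

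\begin{theorem}[\textbf{Logarithmic estimate}]\label{teo:log_intro}
Let $\{M_t\}_{t\in[0,T)}$ be a smooth flow \eqref{flow} of closed embedded surfaces of genus $g$ in $\R^3.$ Then, with $C=C(\Phi,\psi),$
$$
\sup_{t<T}\int_{M_t}\log m\,d\cH^2+\int_0^T\!\!\int_{M_t}\big(\kappa^2\log m+|\nabla\log m|^2\big)\,d\cH^2dt\le C\Big(\int_{M_0}\log m\,d\cH^2+gT\Big).
$$
\end{theorem}

Two-point functions for inscribed balls were used by Andrews \cite{Andrews}, and the good gradient term in their evolution was found by Brendle \cite{Brendle}. The idea of integrating the logarithm of a separation function is from \cite{BK}, and the use of the Gauss--Bonnet theorem along the flow is from \cite{Ilmanen}. Our estimate rests on two further observations. First, for the \emph{sum} $\mu_++\mu_-$ the gradient terms combine to give a coercive inequality for $\log m.$ Second, the anisotropy produces an error at the second contact point which cannot be absorbed pointwise, but can be integrated, since the contact map is injective and its Jacobian is bounded below.

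On a surface, a Dirichlet bound for $\log m$ gives high integrability of $m$ by an inequality of Moser--Trudinger type. As in the theory of tangent-point energies \cite{KSM}, this gives $C^{1,\alpha}$ bounds. To pass through singularities we apply the estimate to the graphs in $\R^4$ given by a regularization of Evans--Spruck type \cite{ES1}. The level sets of these graphs have no genus bound, so Gauss--Bonnet is not available. In its place we count the saddle points of the limiting level sets by means of linking numbers, using a version of White's topological monotonicity \cite{White}.

In section \ref{sec:log} we prove a localized form of Theorem \ref{teo:log_intro} in every dimension. Section \ref{sec:graphs} introduces the approximating graphs, and section \ref{sec:topology} bounds their curvature. Theorem \ref{teo:main} and Corollary \ref{cor:gmm} are proved in section \ref{sec:proof}. The appendix lists the known facts that we use.

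\section{Inscribed Wulff shapes}\label{sec:log}

\subsection*{Notation}
In this section $\Phi$ and $\psi$ are defined on $\R^{n+1},$ and constants depend only on $n,\Phi,\psi.$ We write $\Phi^o$ for the dual norm, $W:=\{\Phi^o\le1\}$ for the Wulff shape, and $D$ for Euclidean derivatives. On a smooth hypersurface $M=\p E$ set
$$
\xi:=D\Phi(\nu),\qquad \omega:=\frac{\nu}{\Phi(\nu)}=D\Phi^o(\xi),\qquad b:=\psi(\omega),\qquad d\sigma:=\Phi(\nu)\,d\cH^n.
$$
The form $G:=D^2\Phi^o(\xi)$ is a metric on $M,$ comparable with the Euclidean one. Norms, adjoints and the gradient $\nabla$ refer to $G,$ and $\dv$ refers to $\sigma.$ The operator $S:=d\xi$ is self-adjoint, its trace is $\kappa,$ and $|S|$ is comparable with the norm of the second fundamental form. Under a variation with velocity $\phi\,\xi$ one has the standard formulas
\begin{equation}\label{variations}
\dot\xi=-\nabla\phi,\qquad \dot{(d\sigma)}=\kappa\phi\,d\sigma,\qquad \dot\kappa=-\dv\nabla\phi-|S|^2\phi.
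\end{equation}

Let $M_t=\p E(t)$ be a smooth embedded solution of \eqref{flow}, parametrized with velocity $-b\kappa\xi.$ We assume that $M_t$ is compact, or compact modulo a lattice of translations. In the second case all functions are periodic and integrals are over one period.

For $x\ne y$ in $M_t$ let $k(x,y)$ be the root, other than the trivial root $0,$ of $\Phi^o(\xi(x)+k(y-x))=1.$ We set $k=0$ if $y-x\in T_xM_t.$ Then
$$
\mu_\pm(x,t):=\max\Big\{1,\,\sup_{y\ne x}\,\pm k(x,y)\Big\},\qquad m:=\mu_++\mu_-.
$$
The number $|y-x|k(x,y)$ is the signed length of the chord of $W$ from $\xi(x)$ in the direction of $y-x.$ It depends smoothly on that direction and vanishes for tangent directions. Hence, in polar coordinates around $x,$ the function $k$ is smooth up to the diagonal, where its value in the direction $\theta$ is $G(S\theta,\theta)/G(\theta,\theta).$ It follows that $\mu_\pm$ are locally semiconvex in $(x,t)$ and that $-\mu_-\le S\le\mu_+.$

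For $L\ge2$ we truncate $\log m$ by setting
$$
\Psi_L(s):=\int_0^s\min\{1,(Le^{-r})^{1/8}\}\,dr,\qquad v_L:=\Psi_L(\log m),\qquad N_L:=|S|^2\min\{1,(L/|S|)^{1/8}\}.
$$
Thus $v_L=\log m$ where $m\le L,$ and $\log L<v_L\le\log L+8$ elsewhere.

\begin{theorem}\label{teo:log}
Let $\varphi\in C^1(\R^{n+1};[0,1]),$ and let $O$ be the set of points at distance at most $\operatorname{diam}W$ from its support. Then for a.e.\ $t$
$$
\frac{d}{dt}\int_{M_t}\varphi^2v_L\,d\sigma+\frac1C\int_{M_t}\varphi^2\big(\kappa^2v_L+|\nabla v_L|^2\big)d\sigma\le C\int_{M_t\cap O}N_L\,d\sigma+C\log L\int_{M_t}|D\varphi|^2d\sigma.
$$
\end{theorem}

Since $\Phi$ and $\psi$ are even, passing to the complement preserves the flow and exchanges $\mu_+$ with $\mu_-.$ So we first study $\mu:=\mu_+.$

\subsection{Contact points}
Fix $t$ and $x\in M_t.$ Let $e_1,\dots,e_n$ be an orthonormal basis of $T_x:=T_xM_t$ with $Se_i=\lambda_ie_i,$ and set $\ell_i:=\mu-\lambda_i\in[0,m].$ Near $(x,t)$ write the flow as a graph
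$$
X(p,t')=x+p-f(p,t')\,\xi(x),\qquad p\in T_x.
$$
Extend covectors $q$ on $T_x$ by zero on $\xi(x),$ and put $F(q):=\Phi(\omega(x)+q)$ and $B(q):=\psi(\omega(x)+q).$ Then
\begin{equation}\label{chart}
f_t=B(Df)F_{ij}(Df)f_{ij},\qquad \xi=DF(q)+\big(F(q)-q\cdot DF(q)\big)\xi(x)\quad\text{with }q=Df.
\end{equation}
At the base point $F=1,$ $F_i=0,$ $F_{ij}=\delta_{ij},$ $B=b$ and $f_{ij}=\lambda_i\delta_{ij}.$ Below, $B_k$ and $F_{ijk}$ are evaluated at $q=0.$ Let $\cL:=\p_t-b\Delta_p,$ evaluated at the base point. From \eqref{chart} we get $\cL f=0$ and $\cL f_k=\lambda_k(\kappa B_k+b\sum_iF_{iik}\lambda_i).$ Therefore
\begin{equation}\label{Lxi}
\cL X=0,\qquad \cL\xi=b|S|^2\xi+\sum_k\Big(\kappa\lambda_kB_k+b\sum_i\lambda_i(\lambda_k-\lambda_i)F_{iik}\Big)e_k.
\end{equation}

The interior of $W_x:=x+(W-\xi)/\mu$ lies in $E(t).$ We call $y\in M_t\cap\p W_x,$ $y\ne x,$ a \emph{contact point} of $x,$ and we mark quantities at $y$ by a subscript. With $z:=y-x$ we have $\xi_y=\xi+\mu z.$ Put
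$$
a:=1-\omega_y\cdot\xi=\mu\,\omega_y\cdot z>0,\qquad \tau_i:=\omega_y\cdot e_i,\qquad \gamma_i:=\frac{\mu\tau_i}{a},\qquad Pe_i:=e_i-\gamma_iz.
$$
So $P:T_x\to T_y$ is the projection along $z.$ The function $x'\mapsto\Phi^o(\xi(x')+\mu(x')(y-x'))$ has a minimum at $x.$ Hence, if $\mu$ is differentiable at $x,$
\begin{equation}\label{first_order}
\mu_i=\ell_i\gamma_i.
\end{equation}

\begin{lemma}\label{lem:P}
Let $\Theta:=P^*P-I.$ Then $P^*P\ge1/C$ and $|\Theta|+|b_y-b|\le C|\tau|.$ If $a$ is small, then $|\tau|^2$ is comparable with $a,$ and
$$
b_y=b+\sum_kB_k\tau_k+O(a),\qquad \Theta_{ii}=-\sum_kF_{iik}\tau_k+O(a+|\tau_i|).
$$
\end{lemma}

\begin{proof}
All these quantities depend only on the pair $\xi\ne\xi_y$ in $\p W.$ The map $P$ is invertible because $W$ is strictly convex. We have $\tau=0$ only for $\xi_y=-\xi,$ and near this configuration $|\tau|$ is comparable with $|\xi+\xi_y|.$ At it, $P=I,$ $G_y=G$ and $b_y=b$ by evenness. By compactness it remains to consider $\xi_y$ close to $\xi.$

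Then $\omega_y=(\omega+q)/F(q)$ with $q$ small, and
$$
\tau=q/F(q),\qquad a=\tfrac12|q|^2+O(|q|^3),\qquad \xi_y-\xi=q+O(|q|^2),\qquad b_y=B(q)/F(q).
$$
Thus $P$ differs by $O(|q|)$ from the reflection of $T_x$ across $q^\perp,$ and $\Theta=O(|q|).$ For a unit vector $\theta\in q^\perp$ we have $P\theta=\theta,$ and by \eqref{chart}
$$
G_y(\theta,\theta)=F(q)^{-1}\,(D^2F(q))^{-1}\theta\cdot\theta=1-F_{ijk}\theta_i\theta_j\tau_k+O(a).
$$
So the form $\Theta_{ij}+F_{ijk}\tau_k$ is $O(|\tau|)$ on $T_x$ and $O(a)$ on $q^\perp.$ The distance of $e_i$ from $q^\perp$ is $|\tau_i|/|\tau|,$ and the last claim follows.
\end{proof}

Suppose that $\mu(\cdot,t)$ is differentiable at $x,$ that $\mu>1,$ and that $\max_i|\lambda_i|\le\mu/2.$ Then the supremum defining $\mu$ is not attained on the diagonal, so $x$ has a contact point. By \eqref{first_order}, $\nabla\mu(x)$ determines $\tau/a,$ that is, the direction of the chord $\omega_y-\omega$ of the strictly convex surface $\{\Phi=1\}.$ Hence the contact point $y(x)$ is unique, and it is a smooth function of $(x,\mu,\nabla\mu).$

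Let $\cG_t$ be the set of such $x$ for which $|S_y|\le K_0\mu,$ where $K_0$ is a large constant fixed in Lemma \ref{lem:one_side}. Set $h(x):=|S(y(x))|$ on $\cG_t,$ and $h:=0$ elsewhere.

\begin{lemma}\label{lem:jacobian}
For every Borel function $\phi\ge0$ we have $\int_{\cG_t}\phi(y(x))\,d\sigma(x)\le C\int_{M_t}\phi\,d\sigma.$
\end{lemma}

\begin{proof}
Suppose $y(x)=y(x')$ with $x\ne x'$ in $\cG_t.$ The shapes $W_x$ and $W_{x'}$ are tangent at this point from the same side. Neither contains $x$ or $x'$ in its interior, so they coincide. Then $x'$ is a second contact point of $x,$ which is impossible. Thus $y$ is injective. In the periodic case it commutes with the lattice, so it is injective on the quotient.

By semiconvexity, $y$ is approximately differentiable a.e.\ on $\cG_t.$ Differentiating $y-\xi_y/\mu=x-\xi/\mu$ gives $(\mu-S_y)\,dy=P(\mu-S).$ Hence $|\det dy|\ge1/C,$ and the area formula gives the claim.
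\end{proof}

\subsection{A differential inequality}

\begin{lemma}\label{lem:one_side}
At a.e.\ $(x,t)$ there is $\gamma\in\R^n$ such that
$$
\mu_i=\ell_i\gamma_i+O(|S|^2),\qquad \cL\mu\le-\frac32\,b\sum_i\ell_i\gamma_i^2+Cm(|S|^2+h^2).
$$
\end{lemma}

\begin{proof}
We may assume that $\mu$ is twice differentiable at $(x,t).$ If $\mu=1,$ then $\mu$ has a minimum there, and we take $\gamma=0.$ So let $\mu>1.$
\smallskip

{\it Case 1: $x$ has a contact point $y.$} Let $X_y$ be the graph chart at $y,$ let $H:T_x\to T_y$ be a linear map, and set $Y(p,t'):=X_y(Hp,t').$ Then $\omega_y\cdot\cL Y=-\Tr[S_y(b_y-bHH^*)].$ Put $\eta:=\xi+\mu(Y-X).$ The function $\Phi^o(\eta)$ is at least $1,$ and it equals $1$ at the base point. Thus $\omega_y\cdot\cL\eta\le b\sum_i|\eta_i|_y^2.$ By \eqref{Lxi} and \eqref{first_order},
$$
\eta_i=\mu He_i-\ell_iPe_i,\qquad \cL\eta=\cL\xi+(\cL\mu)z+\mu\cL Y-2b\sum_i\mu_i(He_i-e_i).
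$$
Consequently
\begin{equation}\label{two_point}
\cL\mu\le-2b\sum_i\ell_i\gamma_i^2+\frac\mu a\,\cT,
\end{equation}
where
$$
\cT:=\mu\Tr[S_y(b_y-bHH^*)]+b\sum_i|\mu He_i-\ell_iPe_i|_y^2-\omega_y\cdot\cL\xi.
$$
We claim that $H$ can be chosen so that
\begin{equation}\label{claimT}
\frac\mu a\,\cT\le C(|S|+h)|\nabla\mu|+C\mu|S|^2.
\end{equation}
Since $|\nabla\mu|^2\le m\sum_i\ell_i\gamma_i^2,$ the lemma then follows from Young's inequality. There are three possibilities.

(i) Let $\max_i|\lambda_i|\le\mu/2$ and $|S_y|>K_0\mu.$ Take $H=0,$ so that $\cT\le\mu b_y\kappa_y+C\mu^2.$ Since $S_y\le\mu,$ we have $\kappa_y\le(C-K_0/C)\mu.$ Thus $\cT\le0$ if $K_0$ is large.

(ii) Let $x\in\cG_t.$ Take $H=P,$ so that $\mu He_i-\ell_iPe_i=\lambda_iPe_i.$ Lemma \ref{lem:P} and \eqref{Lxi} give
$$
\cT\le C\mu h|\tau|+C|S|^2(|\tau|+a).
$$
By \eqref{first_order}, $\mu|\tau|/a=|\gamma|\le2|\nabla\mu|/\mu,$ and \eqref{claimT} follows.

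(iii) Let $\max_i|\lambda_i|>\mu/2,$ so that $\mu$ and all $\ell_i$ are $O(|S|).$ Take $H=\sqrt{b_y/b}\,P(I+\Theta)^{-1/2}.$ The first term of $\cT$ vanishes, and $\cT=O(|S|^2).$ This suffices unless $a$ is small. For small $a,$ by Lemma \ref{lem:P} the second term of $\cT$ equals
\begin{multline*}
n\mu^2b_y-2\mu\sqrt{bb_y}\sum_i\ell_i\big((I+\Theta)^{1/2}\big)_{ii}+b\sum_i\ell_i^2(1+\Theta_{ii})\\
=b|S|^2+\mu\kappa\sum_kB_k\tau_k-b\sum_i\lambda_i\ell_i\Theta_{ii}+O(a|S|^2).
\end{multline*}
Subtracting $\omega_y\cdot\cL\xi$ and using $\lambda_k-\lambda_i=\ell_i-\ell_k,$ we find
$$
\cT=\sum_k\Big(\kappa B_k+b\sum_i\lambda_iF_{iik}\Big)\ell_k\tau_k-b\sum_i\lambda_i\ell_i\Big(\Theta_{ii}+\sum_kF_{iik}\tau_k\Big)+O(a|S|^2).
$$
By Lemma \ref{lem:P} again, $\cT\le C|S|\sum_k\ell_k|\tau_k|+Ca|S|^2.$ In view of \eqref{first_order} this is \eqref{claimT}.
\smallskip

{\it Case 2: $x$ has no contact point.} Then $\mu$ is an eigenvalue of $S,$ say $\mu=\lambda_1.$ The matrix $Y:=\mu\,(D^2F(Df))^{-1}-D^2f$ is nonnegative near the base point, where it equals $\operatorname{diag}(\ell_j).$ Let $Z_{ij}:=\p_iY_{1j}.$ Evaluate $Y$ on the vector $e_1+\sum_{i,j}c_{ij}p_ie_j$ and minimize over the constants $c_{ij}.$ This gives
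$$
Z_{ij}=0\quad\text{if }\ell_j=0,\qquad \cL Y_{11}\le-2b\sum_i\sum_{\ell_j>0}\frac{Z_{ij}^2}{\ell_j}.
$$
We have $Z_{ij}=\mu_i\delta_{1j}-f_{1ij}+O(|S|^2).$ The shape $W_x$ lies on one side of $M_t$ and osculates it along $e_1,$ so $f_{111}=O(\mu^2).$ From $Z_{i1}=0$ we get $\mu_i=f_{11i}+O(|S|^2),$ and hence
$$
\mu_j=-Z_{1j}+O(|S|^2),\qquad |\nabla\mu|+|D^2f_1|\le C(|Z|+|S|^2).
$$
Differentiating \eqref{chart} twice along $e_1$ gives $\cL f_{11}=O(|S||D^2f_1|+|S|^3).$ Therefore $\cL\mu=\cL Y_{11}+O(|S||Z|+|S|^3).$ Since $\ell_j\le C|S|,$ Young's inequality gives the lemma, with $\gamma_j:=-Z_{1j}/\ell_j$ if $\ell_j>0$ and $\gamma_j:=0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:log}]
Apply Lemma \ref{lem:one_side} to $\mu_+$ and to $\mu_-.$ The corresponding numbers $\ell_i^\pm=\mu_\pm\mp\lambda_i$ satisfy $\ell_i^++\ell_i^-=m.$ By the Cauchy--Schwarz inequality,
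$$
(\ell_i^+\gamma_i^++\ell_i^-\gamma_i^-)^2\le m\big(\ell_i^+(\gamma_i^+)^2+\ell_i^-(\gamma_i^-)^2\big).
$$
Since $|S|\le Cm,$ we obtain $\cL m\le-\frac43b|\nabla m|^2/m+Cm(|S|^2+h_+^2+h_-^2).$ Let $v:=\log m.$ Then $\cL v=\cL m/m+b|\nabla v|^2$ and $b\Delta_pv=\dv(b\nabla v)+O(|S||\nabla v|).$ Hence
\begin{equation}\label{key}
\p_tv-\dv(b\nabla v)\le-\frac b4|\nabla v|^2+C(|S|^2+h_+^2+h_-^2)
\end{equation}
almost everywhere. It also holds in distributions, because $v$ is locally semiconvex.

Test \eqref{key} with $\varphi^2\Psi_L'(v).$ Using $\Psi_L''\ge-\Psi_L'/8,$ $\p_t\,d\sigma=-b\kappa^2d\sigma$ and Young's inequality, we obtain the theorem with $\int\varphi^2\Psi_L'(v)(|S|^2+h_+^2+h_-^2)\,d\sigma$ in place of $\int_ON_L\,d\sigma.$ Since $|S|,h_\pm\le Cm,$ we have $\Psi_L'(v)|S|^2\le CN_L$ and $\Psi_L'(v)h_\pm^2\le CN_L(y_\pm(x)).$ Also $|y_\pm(x)-x|\le\operatorname{diam}W.$ Lemma \ref{lem:jacobian} completes the proof.
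\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:log_intro}]
For $n=2$ we have $|S|^2=\kappa^2-2\det S.$ By the degree formula, $\int\det S\,d\sigma=\frac12\chi(M_t)P_\Phi(W)\ge-gP_\Phi(W).$ Moreover $\iint b\kappa^2\,d\sigma dt\le\sigma(M_0)$ and $m\ge2.$ Now take $\varphi\equiv1$ in Theorem \ref{teo:log} and let $L\to+\infty.$
\end{proof}

\section{Approximation by graphs}\label{sec:graphs}

We return to the setting of Theorem \ref{teo:main}. By Lemma \ref{lem:short} we may assume that $\p E_0$ is smooth. Let $g$ be its genus, let $\sd_{E_0}$ be smooth in $\{|\sd_{E_0}|\le2c_0\},$ and fix $T$ larger than the extinction time. From now on $C$ may depend on $\Phi,\psi,E_0,T,$ but not on the parameters $\e,\delta,L$ below. We take $\delta>0$ so small that all its multiples which occur are less than $c_0/2.$

\subsection{The graphs}
Extend $\Phi$ to $\R^4$ by
$$
\hat\Phi(p,s):=\int_{\R^3}(\Phi-\lambda|\cdot|)(p+sy)\,\varrho(y)\,dy+\lambda|(p,s)|,
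$$
where $\varrho$ is an even mollifier. This is a smooth even elliptic anisotropy with $\hat\Phi(p,s)\ge\hat\Phi(p,0)=\Phi(p).$ Extend $\psi$ to any mobility $\hat\psi$ on $\R^4.$

Let $Q$ be an open cube containing $\{\sd_{E_0}\le2c_0\}.$ Let $u_0$ be a smooth $Q$-periodic Morse function which equals $-\sd_{E_0}$ in $\{|\sd_{E_0}|\le c_0\}$ and satisfies $|u_0|>c_0$ elsewhere in $Q.$ By comparison with planes, for $|c|<c_0$ the periodic solution of the level set equation with datum $u_0$ has the same sets $\{u>c\}$ and $\{u\ge c\}$ in $Q$ as the solution of \eqref{levelset}. In this section $u$ denotes the periodic solution.

Let $M_t^\e=\{(x,z):\e z=u^\e(x,t)\}$ be the $(\hat\Phi,\hat\psi)$-flow of graphs with $u^\e(\cdot,0)=u_0,$ that is,
$$
u_t^\e=\hat\psi(-Du^\e,\e)\,\hat\Phi_{p_ip_j}(-Du^\e,\e)\,u^\e_{ij}.
$$
By the maximum principle $|Du^\e|\le C,$ so $u^\e$ is smooth for all times. By the stability of viscosity solutions, $u^\e\to u$ uniformly for $t\le T$ as $\e\to0^+.$ We use the notation of section \ref{sec:log} on $M_t^\e,$ and we set $w:=\omega\cdot\mathbf e_4.$ Then
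\begin{equation}\label{w_basic}
\e/C\le w\le C,\qquad w\,d\sigma=dx,\qquad \e\,d\sigma=\hat\Phi(-Du^\e,\e)\,dx.
\end{equation}
For nonnegative functions $\phi=\phi^\e$ on the graphs write
$$
[\phi]:=\limsup_{\e\to0^+}\,\e\int_0^T\!\!\int_{M_t^\e}\phi\,d\sigma dt,\qquad \av{\phi}_\delta:=\frac1\delta\big[\phi\,1_{\{|\e z|<\delta\}}\big].
$$
By a \emph{$\delta$-cutoff} we mean a function $\varphi$ of $\e z,$ with values in $[0,1],$ which equals $1$ for $|\e z|\le\delta,$ vanishes for $|\e z|\ge3\delta/2,$ and satisfies $|D\varphi|\le C\e/\delta.$

\begin{lemma}\label{lem:basic}
Let $R:=w^{1/2}(|S|^2+|\nabla\log w|^2).$ Then:
\begin{itemize}
\item[\rm(a)] $[1+\kappa^2]\le C,$ $[w^{1/2}]=0,$ and $\limsup_{\e}\sup_t\frac\e\delta\,\sigma(M_t^\e\cap\{|\e z|<\delta\})+\av{\kappa^2}_\delta\le C;$
\item[\rm(b)] $[|S|^s]<+\infty$ for every $s\in(0,2);$
\item[\rm(c)] $\av{R}_\delta\le C\av{w^{1/2}\kappa^2}_{2\delta}\le C.$
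\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi$ be $1$ or a $\delta$-cutoff. By \eqref{variations},
$$
\frac d{dt}\int\varphi^2d\sigma+\frac1C\int\varphi^2\kappa^2d\sigma\le C\int|D\varphi|^2d\sigma.
$$
At $t=0$ we have $\e\int\varphi^2d\sigma\le C$ in the first case and $\le C\delta$ in the second. By \eqref{w_basic} and H\"older's inequality, $\e\int w^{1/2}d\sigma\le C\sqrt\e$ for all $t.$ This proves (a).

The function $w$ is generated by vertical translations, so it solves the linearized equation. By \eqref{variations},
$$
\p_tw=b(\dv\nabla w+|S|^2w)+O(|\kappa||\nabla w|),\qquad \p_t(1/b)=G(Y,\nabla(b\kappa)),
$$
where the tangent field $Y$ is a smooth function of $\nu.$ Let $p<1,$ $p\ne0.$ Integrating by parts the terms containing $\dv\nabla w$ and $\nabla(b\kappa),$ we get
\begin{multline*}
\frac d{dt}\int\frac{\varphi^2w^p}{b}\,d\sigma=p\int\varphi^2w^p\big(|S|^2+(1-p)|\nabla\log w|^2\big)d\sigma\\
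+O\Big(\int w^p\,(\varphi|\kappa|+|D\varphi|)\,\varphi\,(|S|+|\nabla\log w|)\,d\sigma\Big).
\end{multline*}
Hence
$$
\iint\varphi^2w^p(|S|^2+|\nabla\log w|^2)\le C_p\sup_t\int\varphi^2w^p+C_p\iint w^p(\varphi^2\kappa^2+|D\varphi|^2).
$$
For $p=1/2$ this gives (c). For $p=(s-2)/s<0$ and $\varphi\equiv1$ it gives $[(w/\e)^p|S|^2]<+\infty,$ because $(w/\e)^p$ is bounded. Now (b) follows from $|S|^s\le(w/\e)^p|S|^2+w/\e$ and $[w/\e]=T|Q|.$
\end{proof}

\begin{lemma}\label{lem:thin}
$[1_{\{m>L\}}]\to0$ as $L\to+\infty.$
\end{lemma}

\begin{proof}
{\it Step 1: convergence of the energies} (as in \cite{ES4,Tonegawa}). As a function of $x,$ the curvature is $\kappa=\dv_x\xi',$ where $\xi':=D_p\hat\Phi(-Du^\e,\e)$ satisfies $\Phi^o(\xi')\le1.$ It solves $\p_t\kappa=\dv_x(D_p^2\hat\Phi\,D(\hat\psi\kappa)),$ so $\int_Q|\kappa|\,dx$ is nonincreasing. At $t=0$ this integral is at most $C\int_Q|D^2u_0|/|Du_0|,$ which is finite since $u_0$ is Morse. Thus, uniformly in $t,$
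\begin{equation}\label{strict}
\e\sigma(M_t^\e)=\int_Qu^\e\kappa\,dx+O(\e)=\int_Qu\,\kappa\,dx+o(1)\le\int_Q\Phi(Du)\,dx+o(1).
\end{equation}

{\it Step 2: parallel surfaces.} Let $\rho\in(0,1),$ and let $M_t^{\e,\rho}$ be the boundary of the Minkowski sum of the subgraph with the $\hat\Phi$-Wulff shape of radius $\rho.$ It is a Lipschitz graph $\{\e z=u^{\e,\rho}\}$ with $|u^{\e,\rho}-u^\e|\le C\rho.$ Each of its points has the form $x+\rho\xi(x),$ where $x\in M_t^\e$ and $\mu_-(x)\le1/\rho.$ At almost every point its normal and its velocity are those of $M_t^\e$ at the foot $x.$ The Jacobian of $x\mapsto x+\rho\xi(x)$ at a foot is $\det(I+\rho S)\le(1+\rho\kappa/3)^3.$

Regard $b$ and $\kappa$ as functions on $M_t^{\e,\rho}$ through the foot. Then
$$
\e\int_0^T\!\!\int_{M_t^{\e,\rho}}b\kappa\,d\sigma dt=\int_Q\big(u^{\e,\rho}(\cdot,0)-u^{\e,\rho}(\cdot,T)\big)dx\le C.
$$
Where $\kappa<0$ the Jacobian is at most $1,$ so by Lemma \ref{lem:basic}(a) the negative part of this integral is bounded. Hence so is the positive part. Splitting according to whether $\kappa\le\rho^{-1/2},$ we obtain
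$$
\e\int_0^T\sigma(M_t^{\e,\rho})\,dt\le(1+\sqrt\rho)^3\,\e\int_0^T\sigma(M_t^\e\cap\{\mu_-\le1/\rho\})\,dt+C\sqrt\rho.
$$
By lower semicontinuity, the lower limit of the left side as $\e,\rho\to0^+$ is at least $\iint\Phi(Du).$ With \eqref{strict} this shows $[1_{\{\mu_->1/\rho\}}]\to0.$ The argument for $\mu_+$ is the same.
\end{proof}

\subsection{Slices}\label{subsec:slices}
To handle the critical points of $u^\e$ we tilt its level sets slightly. For $\vartheta$ in the unit ball of $\R^3$ and $|c|<c_0/2$ let
$$
E_\e(c,t):=\{x\in Q:\,u^\e(x,t)-\e\,\vartheta\cdot x>c\},\qquad \Sigma=\Sigma_\e(c,t):=\p E_\e(c,t).
$$
For small $\e$ and a.e.\ $c$ this is a smooth closed surface in $Q.$ It is the projection of a hyperplane section of $M_t^\e,$ and the projection changes lengths by at most a factor $\sqrt2.$ We use it to regard functions on $M_t^\e$ as functions on $\Sigma.$ We write $S_\Sigma$ and $\kappa_\Sigma$ for the $\Phi$-curvatures of $\Sigma$ in $\R^3.$

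Let $q:=Du^\e/\e-\vartheta.$ By the coarea formula, $d\cH^2dc=\e|q|w\,d\sigma,$ and $|q|w\le C.$ Let $A$ be the Euclidean second fundamental form of $M_t^\e,$ viewed as a symmetric $4\times4$ matrix with $A\nu=0.$ Then $A\mathbf e_4$ is the tangential gradient of $\nu_4,$ so $|A\mathbf e_4|\le C(|\nabla w|+w|S|).$ The second fundamental form of $\Sigma$ is
$$
(X,Y)\mapsto\frac{1}{\nu_4|q|}\,A\big((X,\vartheta\cdot X),(Y,\vartheta\cdot Y)\big).
$$
For small $w$ we have $\nu_4|q|=1+O(w),$ and $\nu$ differs from $(\nu_\Sigma,0)$ by $O(w).$ Hence there is $w_0>0$ with the following properties.
\begin{itemize}
\item Where $w\le w_0,$ we have $|q|w\ge1/C$ and
\begin{equation}\label{slice_curv}
|\kappa_\Sigma-\kappa|\le C(|\nabla w|+w|S|),\qquad |S|\le C(|S_\Sigma|+|\nabla w|).
\end{equation}
At such points the hyperplane is uniformly transversal to $M_t^\e.$ So $E_\e(c,t)$ has interior and exterior tangent balls of radius $1/(Cm)$ there.
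\item Where $w>w_0,$ we have $|q|\le C$ and $|S_\Sigma|\le C|S|/|q|.$
\end{itemize}
Set
$$
\sav{\phi}_\delta:=\limsup_{\e\to0^+}\frac1\delta\int_0^T\!\!\int_{-\delta}^\delta\int_{\Sigma_\e(c,t)}\phi\,d\cH^2dc\,dt.
$$
For every choice of $\vartheta=\vartheta_\e$ we have $\sav{\phi}_\delta\le C\av{\phi}_{2\delta}$ and $\av{\phi1_{\{w\le w_0\}}}_\delta\le C\sav{\phi}_{2\delta}.$ Moreover $\int_{|\vartheta|<1}d\vartheta/|q|\le C$ at every point. Averaging in $\vartheta,$ for each $\delta$ we can therefore choose $\vartheta_\e$ so that
\begin{equation}\label{good_tilt}
\sav{(\kappa_\Sigma-\kappa)^2}_\delta\le C\av{R}_{2\delta},\qquad\text{and hence}\qquad \sav{\kappa_\Sigma^2}_\delta\le C.
\end{equation}

\section{Topological bounds for the curvature}\label{sec:topology}

In this section we bound the right-hand side in Theorem \ref{teo:log}.

\begin{proposition}\label{prop:curv}
$\av{N_L}_\delta\le C$ for all $L\ge2$ and all small $\delta.$
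\end{proposition}

Now $u$ is again the solution of \eqref{levelset}. We call $c$ \emph{generic at time $t$} if $c$ is not a local extremal value of $u(\cdot,t)$ and $|\{u(\cdot,t)=c\}|=0.$ For each $t$ only countably many values are not generic.

\subsection{Linking numbers}
Let $g(c,t)$ be the rank of the linking pairing between $H_1(\{u(\cdot,t)>c\};\Z_2)$ and $H_1(\{u(\cdot,t)<c\};\Z_2).$ If the two sets are the two sides of a smooth closed surface, this rank is its genus. The next lemma adapts an idea of White \cite{White}.

\begin{lemma}\label{lem:linking}
The function $g(c,\cdot)$ is nonincreasing. In particular $g(c,t)\le g$ for $|c|<c_0.$
\end{lemma}

\begin{proof}
Fix $t_1<t_2$ and $c'<c''.$ The equation is geometric, and by evenness it is invariant under $u\mapsto-u.$ So continuous functions of solutions are solutions \cite[Section 4.2]{Giga}. In particular $v:=\min\{u-c',c''-u\}$ is a solution. The set $\cU:=\{v>0\}\cap(\R^3\times[t_1,t_2])$ is bounded. Let $\cU_1$ be its slice at time $t_1.$ We claim that $H_1(\cU_1;\Z_2)\to H_1(\cU;\Z_2)$ is onto. Equivalently, every double cover $\pi:\tilde\cU\to\cU$ which is trivial over $\cU_1$ is trivial.

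Let $s=\pm1$ label the two sheets over $\cU_1.$ On $\tilde\cU$ we seek a viscosity solution $\tilde v$ with
$$
|\tilde v|\le v\circ\pi,\qquad \tilde v=s\,(v\circ\pi)\quad\text{at }t=t_1.
$$
The comparison principle holds among functions with this bound. Indeed, a positive supremum of the difference of a subsolution and a supersolution is attained in a compact set $\{v\circ\pi\ge\text{const}>0\}.$ Near it the cover is uniformly locally Euclidean, so the doubling of variables of \cite{CGG} applies without change.

The functions $\pm v\circ\pi$ are solutions. At an initial point with $s=1$ we obtain lower barriers as follows. Take a solution whose initial datum is at most $v,$ is close to $v$ at the given point, and equals $-\max v$ outside a tiny ball. It becomes constant after a tiny time, so it lifts to $\tilde\cU.$ Then take its maximum with $-v\circ\pi.$ Upper barriers at points with $s=-1$ are symmetric. Perron's method now gives a unique continuous solution $\tilde v.$

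By uniqueness, $\tilde v$ is odd under the deck transformation. So $|\tilde v|$ descends to a solution on $\cU$ with the same initial and boundary values as $v.$ Hence $|\tilde v|=v\circ\pi>0,$ and the sign of $\tilde v$ trivializes the cover. This proves the claim.

By the claim, any cycles in $\{u(\cdot,t_2)>c\}$ and $\{u(\cdot,t_2)<c\}$ are homologous to cycles at time $t_1,$ through $2$-chains contained in $\{u>c\}$ and $\{u<c\}$ respectively. These chains are disjoint in $\R^3\times[t_1,t_2].$ So the linking numbers at the two times agree.
\end{proof}

\subsection{Counting saddles}
Fix $t$ and a generic $c$ with $|c|<c_0.$ Write $U:=\{u(\cdot,t)>c\}$ and $V:=\{u(\cdot,t)<c\}.$ We call $x$ a \emph{saddle with normal $e$} if there are $\alpha_1,\alpha_2>0$ and orthonormal coordinates $(p_1,p_2,p_3),$ centered at $x$ with third axis $e,$ such that near $x$
$$
\{p_3<\alpha_1p_1^2-\alpha_2p_2^2-o(p_1^2+p_2^2)\}\subset U,\qquad \{p_3>\alpha_1p_1^2-\alpha_2p_2^2+o(p_1^2+p_2^2)\}\subset V.
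$$
Its \emph{height} is $x\cdot e.$ Let $\mathfrak s(e)$ be the number of distinct heights of saddles with normal $e,$ and let $\mathfrak S(c,t)$ be the upper integral of $\mathfrak s$ over the unit sphere.

We say that uniformly bounded smooth open sets $D_j$ \emph{approximate} $U$ if every compact subset of $U$ is eventually contained in $D_j,$ and every compact subset of $V$ is eventually disjoint from $\overline{D_j}.$

\begin{lemma}\label{lem:count}
Let $D_j$ and $D_j'$ approximate $U,$ with $\overline{D_j}\subset U$ and $\R^3\setminus D_j'\subset V.$ Then
$$
\mathfrak S(c,t)\le4\pi g+C\liminf_j\int_{\p D_j}\kappa^2d\cH^2+C\liminf_j\int_{\p D_j'}\kappa^2d\cH^2.
$$
\end{lemma}

\begin{proof}
Fix $e,$ put $H(x):=x\cdot e,$ and take finitely many saddles $x_i$ with normal $e$ and distinct heights $a_i.$ In the coordinates at $x_i,$ for small $s>0,$ the two arcs $(\pm s,0,\alpha_1s^2/2)$ lie in $U\cap\{H>a_i\}.$ The two arcs $(0,\pm s,-\alpha_2s^2/2)$ lie in $V\cap\{H<a_i\}.$ The first two can be joined in $U$ just below $x_i,$ and the last two can be joined in $V$ just above $x_i.$ Each saddle is of at least one of the following types.
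\smallskip

{\it Type 1: the upper arcs lie in distinct components $Z_i,Z_i'$ of $U\cap\{H>a_i\}.$} Suppose there are $k\ge1$ such saddles. Any two sets in the family $\{Z_i,Z_i'\}_i$ are nested or disjoint. Take its minimal members as the vertices of a graph. For each $i$ draw an edge between a vertex contained in $Z_i$ and a vertex contained in $Z_i'.$

This graph has no cycle. Otherwise let $i$ be the lowest edge of a cycle. The endpoints of every other edge of the cycle lie in one component of $U\cap\{H>a_i\},$ and so $Z_i=Z_i',$ a contradiction. Thus there are at least $k+1$ vertices, and they are pairwise disjoint. Since $\overline{D_j}\subset U,$ for large $j$ each of them contains a local maximum point of $H$ on $\overline{D_j}.$ Hence $k\le\liminf_j\mathfrak n(D_j,e),$ where $\mathfrak n(D,e)$ is the number of local extrema of $H$ on $\p D.$
\smallskip

{\it Type 2: the lower arcs lie in distinct components of $V\cap\{H<a_i\}.$} The same argument applies, and at most one vertex is unbounded. So there are at most $\liminf_j\mathfrak n(D_j',e)$ such saddles.
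\smallskip

{\it Type 3: neither of the above holds.} Then the upper arcs close up to a loop through $x_i$ in $(U\cap\{H>a_i\})\cup\{x_i\}.$ Pushing it slightly down at $x_i$ gives a loop $\Lambda_i\subset U.$ In the same way the lower arcs give a loop $\Lambda_i'\subset V,$ pushed slightly up at $x_i.$ After one crossing change at $x_i$ these two loops are separated by the plane $\{H=a_i\}.$ So their linking number is odd. If $a_k<a_i$ and the pushes are small, then $\Lambda_i$ and $\Lambda_k'$ are separated by a plane. The linking matrix is thus triangular with unit diagonal. By Lemma \ref{lem:linking} there are at most $g$ saddles of this type.
\smallskip

We conclude that $\mathfrak s(e)\le g+\liminf_j\mathfrak n(D_j,e)+\liminf_j\mathfrak n(D_j',e).$ At a local extremum the Gauss curvature $K$ is nonnegative. By the area formula for the Gauss map,
$$
\int\mathfrak n(D,e)\,de\le2\int_{\p D}K^+\le C\int_{\p D}(\det S)^+\le C\int_{\p D}\kappa^2.
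$$
Fatou's lemma finishes the proof.
\end{proof}

For a set $D$ let $\Gamma_\rho(D)$ be the set of points at which two open balls of radius $\rho$ touch, one contained in $D$ and the other in $\R^3\setminus\overline D.$

\begin{lemma}\label{lem:weak}
Let $D_j$ approximate $U,$ and let $\rho>0.$ Let $\chi_j:\p D_j\to[0,1]$ be Lipschitz functions which vanish outside $\Gamma_\rho(D_j)$ and satisfy $\sup_j\int_{\p D_j}|\nabla\chi_j|<+\infty.$ Then, with $C$ independent of $\rho,$
$$
\limsup_j\Big(-\int_{\p D_j}\chi_j\det S\,d\cH^2\Big)\le C\,\mathfrak S(c,t).
$$
\end{lemma}

\begin{proof}
We use a partition of unity and Lemma \ref{lem:balls}, and we pass to a subsequence. In each chart $\Gamma_\rho(D_j)$ lies on the graph of a function $f_j,$ and $f_j\to f$ weakly-$*$ in $W^{2,\infty}.$ The set $\{\chi_j>0\}$ is open in that graph. So $\chi_j,$ extended by zero, is bounded in $W^{1,1}$ as a function of the planar variable, and $\chi_j\to\chi$ in $L^1.$ Now $\det S$ is the product of $\det D^2f_j$ and a smooth positive function of $Df_j,$ and $\det D^2f_j\to\det D^2f$ weakly-$*$ in $L^\infty.$ Hence the upper limit in the statement is at most $C\int K^-d\cH^2,$ the integral being taken over the union of the sets $\{\chi>0\}$ in the limit graphs.

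The support of $\chi$ consists of limits of points of $\Gamma_\rho(D_j).$ At each such point there are two balls of radius $\rho,$ tangent to the graph of $f,$ contained in $\{u\ge c\}$ and $\{u\le c\}.$ Since $c$ is generic, they lie in $U$ and $V.$ Let $p_0$ be a density point of $\{\chi>0\}$ at which $Df$ is differentiable and $K<0.$ Every $p$ is within $o(|p-p_0|)$ of the support of $\chi.$ So near $p_0$ the balls cover everything except a layer of thickness $o(|p-p_0|^2)$ around the graph. Thus the point over $p_0$ is a saddle.

By the area formula, $\int K^-$ is the integral over $e$ of the number of these saddles with normal $e.$ It remains to see that for a.e.\ $e$ their heights are distinct. Up to a null set, these saddles form countably many disjoint pieces on which the Gauss map has a Lipschitz inverse $X_i.$ Since $e\cdot dX_i=0,$ the function $e\mapsto e\cdot X_i(e)$ and its approximate differential determine $X_i(e).$ Hence for $i\ne k$ the set $\{e\cdot X_i=e\cdot X_k\}$ is null.
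\end{proof}

\subsection{Proof of Proposition \ref{prop:curv}}
{\it Step 1.} We show that
\begin{equation}\label{resolved}
\av{|S|^21_{\{m\le L\}}}_\delta\le C.
\end{equation}
Choose $\vartheta_\e$ so that \eqref{good_tilt} holds with $4\delta$ in place of $\delta.$ Let $\chi:=\chi_0(m/L)\,\chi_0(2w/w_0),$ where $\chi_0$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,+\infty).$ Theorem \ref{teo:log} with a $4\delta$-cutoff and Lemma \ref{lem:basic}(b) give $\av{|\nabla v_{2L}|^2}_{4\delta}<+\infty.$ Here we used that $m\le C$ on $M_0^\e\cap\{|\e z|<c_0/2\}.$ Hence $\sav{|\nabla\chi|}_{2\delta}$ is finite, although it may depend on $L$ and $\delta.$

The region $\{m\le L,\ w>w_0/2\}$ does not contribute to \eqref{resolved}, since $[w^{1/2}]=0.$ By \eqref{slice_curv}, Lemma \ref{lem:basic}(c), \eqref{good_tilt} and the identity $|S_\Sigma|^2=\kappa_\Sigma^2-2\det S_\Sigma,$ it suffices to prove that along any sequence $\e\to0^+$
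\begin{equation}\label{det_bound}
\limsup_\e\int_0^T\!\!\int_{-2\delta}^{2\delta}\Big(-\int_{\Sigma_\e(c,t)}\chi\det S_\Sigma\,d\cH^2\Big)dc\,dt\le C\delta.
\end{equation}

Let $I(c,t):=\liminf_\e\int_{\Sigma_\e(c,t)}\kappa_\Sigma^2,$ with the value $+\infty$ assigned to nonsmooth slices. Let $I^\pm(c,t):=\liminf_jI(c\pm1/j,t).$ By Fatou's lemma and \eqref{good_tilt}, the integrals of $I^\pm$ over $(-2\delta,2\delta)\times(0,T)$ are at most $C\delta.$ Apply Lemma \ref{lem:count} to the sets $E_{\e_j}(c\pm1/j,t),$ with suitable $\e_j\ll1/j.$ For generic $c$ we get
$$
\mathfrak S(c,t)\le C\big(g+I^+(c,t)+I^-(c,t)\big).
$$
For $\theta>0$ put
$$
\Xi_\e(c,t):=-\int_{\Sigma_\e(c,t)}\big(\chi\det S_\Sigma+\theta|\nabla\chi|\big)\,d\cH^2.
$$
On each slice, $\chi$ vanishes outside $\Gamma_\rho(E_\e(c,t))$ with $\rho=1/(CL).$ By Lemma \ref{lem:balls}, $\int\chi|\det S_\Sigma|$ is bounded by a constant depending only on $L$ and the data. So $\Xi_\e$ is bounded above, and it tends to $-\infty$ along any subsequence on which $\int|\nabla\chi|\to+\infty.$ Lemma \ref{lem:weak} thus gives $\limsup_\e\Xi_\e\le C(g+I^++I^-)$ for a.e.\ $(c,t).$ By Fatou's lemma, the left side of \eqref{det_bound} is at most $C\delta+2\delta\theta\sav{|\nabla\chi|}_{2\delta}.$ Letting $\theta\to0^+$ proves \eqref{det_bound}.
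\smallskip

{\it Step 2.} For any $L',L''\ge2$ we have pointwise
$$
N_L\le|S|^21_{\{m\le L''\}}+(L')^21_{\{m>L''\}}+L^{1/8}(L')^{-1/16}|S|^{31/16}.
$$
Apply $\av{\cdot}_\delta,$ and use \eqref{resolved}, Lemma \ref{lem:thin} and Lemma \ref{lem:basic}(b). Let first $L''\to+\infty$ and then $L'\to+\infty.$ \qed

\section{Regularity of the innermost and outermost flows}\label{sec:proof}

Theorem \ref{teo:log} with a $\delta$-cutoff and Proposition \ref{prop:curv} give
\begin{equation}\label{main_est}
\limsup_{\e\to0^+}\,\sup_{t\le T}\,\frac\e\delta\int_{M_t^\e\cap\{|\e z|<\delta\}}v_L\,d\sigma+\av{\kappa^2v_L+|\nabla v_L|^2}_\delta\le C.
\end{equation}
It follows that $\av{w^{1/2}\kappa^2}_\delta\le CL^2\av{w^{1/2}}_\delta+C/\log L=C/\log L$ for every $L.$ Hence $\av R_\delta=0,$ by Lemma \ref{lem:basic}(c). Since $v_L$ is bounded, \eqref{good_tilt} now yields
$$
\sav{(1+\kappa_\Sigma^2)v_L+|\nabla v_L|^2+L\,1_{\{w>w_0\}}}_\delta\le C.
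$$
Take $L=j,$ and choose $\e_j\to0^+$ fast enough. Write $D_j:=E_{\e_j}(c,t)$ and
$$
\Lambda_\delta(c,t):=1+\liminf_j\int_{\p D_j}\Big((1+\kappa_\Sigma^2)v_j+|\nabla v_j|^2+j\,1_{\{w>w_0\}}\Big)d\cH^2.
$$
By Fatou's lemma,
\begin{equation}\label{Lambda_est}
\int_0^T\!\!\int_{-\delta}^\delta\Lambda_\delta(c,t)\,dc\,dt\le C\delta.
\end{equation}

\subsection{Regularity of good slices}
For $r\in(0,1]$ we call a bounded open set $U$ \emph{$r$-regular} if the following holds for every $x\in\p U.$ In $B_r(x),$ the set $U$ is the subgraph over the tangent plane at $x$ of a function $f$ with $[Df]_{C^{0,1/2}}\le r^{-1/2}.$

\begin{lemma}\label{lem:slice}
Let $c$ be generic at time $t,$ and let $\Lambda:=\Lambda_\delta(c,t)<+\infty.$ Then $U:=\{u(\cdot,t)>c\}$ is $e^{-C\Lambda}$-regular, and $\p U=\{u(\cdot,t)=c\}.$
\end{lemma}

\begin{proof}
Pass to a subsequence on which the integrals defining $\Lambda$ are at most $\Lambda.$ Let $\alpha(s)$ be the area of $\{v_j>s\}\subset\p D_j,$ and let $l(s)$ be the length of $\{v_j=s\}.$ We have $\int_{\{v_j>s\}}(1+\kappa_\Sigma^2)\le\Lambda/s.$ So Lemma \ref{lem:MS} and H\"older's inequality give $\alpha(s)\le1$ and $\alpha(s)\le Cl(s)^2$ for a.e.\ $s\ge s_0:=C\Lambda.$ By the coarea formula, $l(s)^2\le-C\alpha'(s)\int_{\{v_j=s\}}|\nabla v_j|.$ Therefore, as long as $\alpha(s)>0,$
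$$
(s-s_0)^2\le C\Big(\int_{s_0}^s\frac{l}{\sqrt\alpha}\Big)^2\le C\Lambda\log\frac1{\alpha(s)}.
$$
Thus $\alpha(s)\le e^{-4s}$ for $s\ge C\Lambda.$

For $s<\log j$ we have $\{v_j>s\}=\{m>e^s\},$ and the area of $\{w>w_0\}$ tends to zero. By section \ref{subsec:slices},
$$
\limsup_j\cH^2(\p D_j\setminus\Gamma_\rho(D_j))\le C\rho^4\qquad\text{for }\rho\le\rho_0:=e^{-C\Lambda}.
$$
Since $c$ is generic, $D_j\to U$ in $L^1,$ and limits of points of $\Gamma_\rho(D_j)$ lie in the closed set $\Gamma_\rho(U).$ By lower semicontinuity, $U$ has finite perimeter and
\begin{equation}\label{few_bad}
P(U,\R^3\setminus\Gamma_\rho(U))\le C\rho^4,\qquad \rho\le\rho_0.
\end{equation}

Let $x\in\p^*U$ and $r\le\rho_0^2/C,$ and suppose that $P(U,B_r(x))\ge r^2.$ By \eqref{few_bad}, $B_r(x)$ meets $\Gamma_\rho(U)$ for $\rho=\sqrt r/C.$ The two balls at such a point give a slab of width $Cr^{3/2}$ containing $x,$ such that one side of it in $B_{2r}(x)$ lies in $U$ and the other lies outside $\overline U.$ In particular $P(U,B_{2r}(x))\ge(2r)^2.$ The hypothesis holds for all small $r,$ because $x\in\p^*U.$ By induction, the slab exists for all $r\le\rho_0^2/C.$

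Every neighborhood of a point of $\{u=c\}$ meets both open sets $\{u>c\}$ and $\{u<c\}.$ Hence $\p^*U$ is dense in $\{u=c\}=\p U,$ and the slabs exist at every point of $\p U.$ Their normals at nearby points and comparable scales $r$ differ by $O(\sqrt r).$ Summing over dyadic scales shows that $\p U$ has a $C^{0,1/2}$ normal and is a graph at scale $\rho_0^2/C.$
\end{proof}

\subsection{Proof of Theorem \ref{teo:main}}
We treat $E=E^-.$ For $E^+$ one uses negative levels, and intersections in place of unions.
\smallskip

{\it Step 1: proof of {\rm(a)} and {\rm(b)}.} Let $\delta_k\to0^+.$ By \eqref{Lambda_est} and Fubini's theorem there are $c_k\in(0,\delta_k),$ generic at a.e.\ time, with $\int_0^T\Lambda_{\delta_k}(c_k,t)\,dt\le C.$ So $\Lambda(t):=\liminf_k\Lambda_{\delta_k}(c_k,t)$ is integrable. For a.e.\ $t,$ Lemma \ref{lem:slice} shows that $E(t)$ is an increasing union of $e^{-C\Lambda(t)}$-regular sets. By the Arzel\`a--Ascoli theorem, $E(t)$ is $r(t)$-regular, where
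\begin{equation}\label{r_int}
\int_0^T\log\frac1{r(t)}\,dt\le C.
\end{equation}
By the semigroup property and Lemma \ref{lem:short}, $E(\cdot)$ is a smooth flow on $(t,t+\theta_0r(t)^2).$ Let $J$ be the union of these intervals and of $(T,+\infty).$ Almost every $t$ is the left endpoint of an interval contained in $J.$ So, by the Lebesgue density theorem, the complement of $J$ is null.

If $r(t)>s,$ then $\rho(t+\theta_0s^2)\ge\theta_0s$ by Lemma \ref{lem:short}. Hence $|\{\rho<\theta_0s\}|\le\theta_0s^2+|\{r\le s\}|,$ and (b) follows from \eqref{r_int}.
\smallskip

{\it Step 2: proof of {\rm(c)}.} By the semigroup property it suffices to compare a time $t\in J$ with time $0.$ Let $k$ be the genus of $\p E(t).$ There are $k$ cycles in $E(t)$ and $k$ cycles outside $\overline{E(t)}$ whose linking matrix is the identity. For small $c>0$ they lie in $\{u>c\}$ and $\{u<c\}$ respectively. So $k\le g$ by Lemma \ref{lem:linking}.
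\smallskip

{\it Step 3: proof of {\rm(d)}.} We may assume $\zeta\ge0,$ and we let $C$ depend on $\zeta.$ Take $\phi_\delta\in C_c^\infty(0,\delta)$ with $0\le\phi_\delta\le2/\delta$ and $\int\phi_\delta=1.$ Use the slices with $\vartheta=0.$ By \eqref{w_basic} and the coarea formula, as $\e\to0^+,$
$$
\mathcal P_{\e,\delta}(t):=\e\int_{M_t^\e}\phi_\delta(\e z)\,\zeta\,d\sigma=\int\phi_\delta(c)\int_{\Sigma_\e(c,t)}\zeta\,\Phi(\nu)\,d\cH^2dc+o(1).
$$
We claim that, for \emph{every} $t,$ this tends to $\int_{\p^*E(t)}\zeta\,\Phi(\nu)\,d\cH^2$ as first $\e\to0^+$ and then $\delta\to0^+.$

In this limit $E_\e(c,t)\to E(t)$ in $L^1,$ uniformly for $c$ in the support of $\phi_\delta.$ So $E(t)$ has finite perimeter by Lemma \ref{lem:basic}(a), and one inequality follows from lower semicontinuity. For the other, let $\rho=1/(CL).$ By \eqref{main_est} and \eqref{w_basic}, the parts of the slices outside $\Gamma_\rho(E_\e(c,t))$ contribute at most $C/\log L$ in the limit. The remaining parts are handled by Lemma \ref{lem:balls}(b). Letting $L\to+\infty$ proves the claim.

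For small $\e$ we have $|\mathcal P_{\e,\delta}'(t)|\le C\frac\e\delta\int_{\{|\e z|<\delta\}}(1+\kappa^2)\,d\sigma.$ Let $I\subset[0,T]$ be a finite union of intervals. Splitting according to whether $m\le L,$ we get from Lemma \ref{lem:basic}(a) and \eqref{main_est}
$$
\limsup_{\e\to0^+}\int_I|\mathcal P_{\e,\delta}'|\,dt\le CL^2|I|+\frac C{\log L}.
$$
This bound is uniform in $\delta,$ so the limit function is absolutely continuous.

The functions $\int\phi_\delta(c)\int_{E_\e(c,t)}\zeta\,dx\,dc$ converge to $\int_{E(t)}\zeta\,dx.$ Their time derivatives are $-\e\int\phi_\delta\,\zeta\,b\kappa\,d\sigma,$ and they obey the same bound. Finally, $\frac d{dt}P_\Phi(E(t))=-\int_{\p E(t)}\psi(\nu)\kappa^2$ on $J,$ which gives \eqref{energy_identity}. \qed

\begin{proof}[Proof of Corollary \ref{cor:gmm}]
(a) The level set minimizing movements converge locally uniformly to $u$ \cite{CDM,CMNP}. Hence every GMM lies between $E^-(t)$ and $E^+(t),$ up to null sets. The volumes of these two sets agree for a.e.\ $t,$ and therefore for all $t$ by Theorem \ref{teo:main}(d).

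(b) By the symmetry and strict convexity of $\Phi,$ Young's law means $\nu\cdot\mathbf e_3=0.$ So reflecting $E_0$ across $\p\Omega$ gives a symmetric set of class $C^2.$ Its innermost flow is symmetric by the uniqueness of $u.$ For $t\in J$ the outer normal at a point of $\p E(t)\cap\p\Omega$ is invariant under the reflection, and hence horizontal. Thus $E(t)\cap\Omega$ is the required evolution.
\end{proof}

\appendix
\section{Some auxiliary results}

The first fact is the anisotropic Michael--Simon inequality of Firester and Tsiamis \cite[Theorem 1.2]{FT}; see \cite{DPP} for earlier cases. It states that $\|V\|(\R^3)\le C\,\cH^2(M)^{1/2}\,|\delta_\Phi V|(\R^3)$ for every rectifiable $2$-varifold $V$ carried by $M,$ with finite mass and finite first variation. We use the following special case.

\begin{lemma}\label{lem:MS}
Let $\Sigma\subset\R^3$ be a smooth closed embedded surface, and let $Z\subset\Sigma$ have finite perimeter $l$ in $\Sigma.$ Then $\cH^2(Z)^{1/2}\le C(\Phi)\big(l+\int_Z|\kappa_\Sigma|\,d\cH^2\big).$
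\end{lemma}

\begin{lemma}\label{lem:balls}
\begin{itemize}
\item[\rm(a)] In any ball of radius $\rho/10,$ the set $\Gamma_\rho(D)$ lies on the graph, over some plane, of a function $f$ with $|Df|\le C$ and $|D^2f|\le C/\rho.$ The balls defining $\Gamma_\rho(D)$ are tangent to this graph.
\item[\rm(b)] Let $D_j$ be uniformly bounded smooth sets converging in $L^1$ to a set $D$ of finite perimeter, and let $\zeta\ge0$ be continuous. Then
$$
\limsup_j\int_{\Gamma_\rho(D_j)}\zeta\,\Phi(\nu)\,d\cH^2\le\int_{\p^*D}\zeta\,\Phi(\nu)\,d\cH^2.
$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) Interior and exterior balls are disjoint. For $x,y\in\Gamma_\rho(D)$ this gives $|(y-x)\cdot\nu(x)|\le|y-x|^2/(2\rho)$ and $|\nu(x)-\nu(y)|\le|x-y|/\rho.$ Now apply Whitney's extension theorem.

(b) Along a subsequence, the graphs from (a) converge in $C^1,$ and $\Gamma_\rho(D_j)$ converges to a compact set $\Gamma$ in the Hausdorff sense. The upper limit is at most $\int_\Gamma\zeta\,\Phi(\nu).$ Because of the limiting balls, at each point of $\Gamma$ the blow-up of $D$ is the half-space with normal $\nu.$ So $\cH^2$-almost all of $\Gamma$ lies in $\p^*D,$ with the same normal.
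\end{proof}

\begin{lemma}[\textbf{Short-time existence}]\label{lem:short}
There is $\theta_0=\theta_0(\Phi,\psi)>0$ with the following property. If $U$ is $r$-regular, there is a smooth embedded solution $U(t),$ $0<t\le\theta_0r^2,$ of \eqref{flow} which converges to $U$ in $C^1$ as $t\to0^+.$ For $s\le r,$ the set $U(\theta_0s^2)$ satisfies both ball conditions with radius $\theta_0s.$ The level set flows of $U$ and $\overline U$ are $U(t)$ and $\overline{U(t)}.$
\end{lemma}

\begin{proof}
By scaling let $r=1.$ Mollifying at a fixed small scale, write $\p U$ as a normal graph, with small $C^1$ norm and bounded $C^{1,1/2}$ norm, over a smooth surface of uniformly bounded geometry. The flow becomes a quasilinear uniformly parabolic equation for the graph function. The standard theory for $C^{1,\alpha}$ data \cite[Chapter VIII]{Lieberman} gives a solution for a uniform time. It is smooth for $t>0,$ has curvature $O(t^{-1/4}),$ and depends continuously on the datum. Adding small constants of either sign to the initial graph function gives classical inner and outer barriers which converge to $U(t).$ By comparison they identify the level set flows.
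\end{proof}

\begin{thebibliography}{99}

\bibitem{Allard} W. K. Allard: A characterization of the area integrand. Symposia Mathematica XIV (1974), 429--444.

\bibitem{ATW} F. Almgren, J. E. Taylor, L. Wang: Curvature-driven flows: a variational approach. SIAM J. Control Optim. 31 (1993), 387--438.

\bibitem{Andrews} B. Andrews: Noncollapsing in mean-convex mean curvature flow. Geom. Topol. 16 (2012), 1413--1418.

\bibitem{ADMS} C. A. Antonini, A. De Rosa, M. Morini, S. Stuvard: Elliptic regularization for anisotropic mean curvature flow. arXiv:2611.27789.

\bibitem{BK} R. H. Bamler, B. Kleiner: On the multiplicity one conjecture for mean curvature flows of surfaces. arXiv:2312.02106.

\bibitem{Brendle} S. Brendle: A sharp bound for the inscribed radius under mean curvature flow. Invent. Math. 202 (2015), 217--237.

\bibitem{CDM} A. Chambolle, D. De Gennaro, M. Morini: Minimizing movements for anisotropic and inhomogeneous mean curvature flows. arXiv:2212.05027.

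\bibitem{CMNP} A. Chambolle, M. Morini, M. Novaga, M. Ponsiglione: Existence and uniqueness for anisotropic and crystalline mean curvature flows. J. Amer. Math. Soc. 32 (2019), 779--824.

\bibitem{CGG} Y.-G. Chen, Y. Giga, S. Goto: Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations. J. Differential Geom. 33 (1991), 749--786.

\bibitem{DPP} G. De Philippis, A. Pigati: Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds. Preprint (2026).

\bibitem{ES1} L. C. Evans, J. Spruck: Motion of level sets by mean curvature I. J. Differential Geom. 33 (1991), 635--681.

\bibitem{ES4} L. C. Evans, J. Spruck: Motion of level sets by mean curvature IV. J. Geom. Anal. 5 (1995), 77--114.

\bibitem{FT} B. Firester, R. Tsiamis: The anisotropic Michael--Simon inequality. arXiv:2608.31164.

\bibitem{Giga} Y. Giga: Surface Evolution Equations. A Level Set Approach. Birkh\"auser, Basel, 2006.

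\bibitem{Ilmanen} T. Ilmanen: Singularities of mean curvature flow of surfaces. Preprint (1995), arXiv:2601.21133.

\bibitem{Kh} Sh. Yu. Kholmatov: Minimizing movements for forced anisotropic curvature flow of droplets. arXiv:2403.09902.

\bibitem{KSM} S. Kolasi\'nski, P. Strzelecki, H. von der Mosel: Characterizing $W^{2,p}$ submanifolds by $p$-integrability of global curvatures. Geom. Funct. Anal. 23 (2013), 937--984.

\bibitem{Lieberman} G. M. Lieberman: Second Order Parabolic Differential Equations. World Scientific, River Edge, 1996.

\bibitem{LS} S. Luckhaus, T. Sturzenhecker: Implicit time discretization for the mean curvature flow equation. Calc. Var. Partial Differential Equations 3 (1995), 253--271.

\bibitem{Tonegawa} Y. Tonegawa: Some remarks on the level set flow by anisotropic curvature. Calc. Var. Partial Differential Equations 10 (2000), 101--118.

\bibitem{White} B. White: The topology of hypersurfaces moving by mean curvature. Comm. Anal. Geom. 3 (1995), 317--333.

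\bibitem{First} Multiplicity one for mean curvature flow of surfaces at the first singular time. Preprint, arXiv:2612.16874.

\end{thebibliography}

\end{document}
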